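# Non-vanishing for a positive proportion of quadratic twists of a GL(2) $L$-function

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Shen [Sh] evaluated the fourth moment of $L(\frac12,\chi_d)$, which is the second moment of the quadratic twists of $\zeta(s)^2$. He followed Soundararajan and Young [SY], who treated cusp forms. Both papers assume GRH, which was removed by Li [Li] and Shen–Stucky [SS].

The main purpose of such moments is non-vanishing. In degree two, however, the second moment is known only with a logarithmic saving. No mollifier of length $X^\delta$ can be inserted, so the standard route to a positive proportion is closed. For $\zeta^2$ one can work in degree one instead, as Soundararajan did [So]. For cusp forms one cannot. This paper obtains a positive proportion without a mollified second moment.

Let $f$ be a self-dual primitive cusp form on $\mathrm{GL}(2)/\mathbb Q$, holomorphic or Maass, of level $q$ and central character $\omega$. Every newform with $\omega=1$ is self-dual. A *family* $\mathcal D$ is the set of fundamental discriminants $d$ coprime to $2q$ with a prescribed sign and prescribed values $\chi_d(p)$ for $p\mid 2q$. It has positive density, and the root number $\varepsilon$ of $f\otimes\chi_d$ is constant on it.

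**Theorem 1.** *For all large $X$ there are $\gg_f X$ discriminants $d\in\mathcal D$ with $|d|\le X$ such that*

* (a) $L'(\frac12,f\otimes\chi_d)\ne0$, *if $\omega=1$ and $\varepsilon=-1$;*
* (b) $\operatorname{ord}_{s=1/2}L(s,f\otimes\chi_d)\le2$, *if $\omega=1$ and $\varepsilon=+1$;*
* (c) $L(\frac12,f\otimes\chi_d)\neq0$, *if $\omega\neq1$ and $\varepsilon=+1$.*

**Theorem 2.** *If $\omega=1$ and $\varepsilon=+1$, then for every $\eta>0$,*
$$\#\{d\in\mathcal D:\ |d|\le X,\ L(\tfrac12,f\otimes\chi_d)\ne0\}\gg_{f,\eta}\frac{X}{(\log X)^{3-2\sqrt2+\eta}},\qquad 3-2\sqrt2=0.1715\ldots$$

Both theorems are unconditional. Theorem 1 has the following consequences.

* For holomorphic $f$ with $\omega=1$, both root numbers occur. So **for every such newform, of any weight and level, a positive proportion of quadratic twists have analytic rank exactly one.** This is the rank one case of the weak Goldfeld conjecture.
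* In weight 2, by [GZ, KoL], a positive proportion of quadratic twists of the abelian variety $A_f$ have rank $\dim A_f$ and finite Tate–Shafarevich group.
* For every irreducible two-dimensional orthogonal Artin representation $\rho$ over $\mathbb Q$, we have $L(\frac12,\rho\otimes\chi_d)\neq0$ for a positive proportion of $d$. Here $\varepsilon=1$ by [FQ]. This is the degree two analogue of Soundararajan's theorem on Chowla's conjecture.

I do not obtain a positive proportion in Theorem 2.

**Previous results.** Infinitely many non-vanishing derivatives were found in [BFH, MM], and $\gg X^{1-\eta}$ in [PP]. Ono and Skinner [OS] found $\gg X/\log X$ non-zero central values for holomorphic forms. Ono [O] gained a power of $\log X$ under a hypothesis modulo 2. The second moments in [Li, KMSS, JST] give $\gg X/\log X$ non-zero values or derivatives. To my knowledge this was the best bound for general forms.

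Positive proportions were known under GRH for the twists [HB], and for special forms with suitable congruences [Ko, KrL]. For elliptic curves, a recent preprint [OA] proves that the mean analytic rank of the twists is $\frac12$, which supersedes both theorems in that case. The recently announced GRH for Dirichlet $L$-functions (see [Liu]) does not cover cusp forms. Neither result is used here.

**Method.** We cut the approximate functional equation into pieces according to the distance $D=\log(X/n)$ from the critical length. The piece at distance $D$ admits a mollifier of length $e^{cD}$, so each piece receives its own mollifier. For the derivative, this piece has typical size about $D^{1/2}$, while the main piece has size $(\log X)^{1/2}$. The quotients of the mollifiers are too large in mean square, so we compare them using low moments.

We use Poisson summation as in [So, SY, Sh], Li's device of inflating $d$ by squares of primes, and the truncated exponentials of [RS, Ha]. Proposition 4 is essentially Li's inequality. We prove it because we need it for all $f$.

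## 2. Preliminaries

Implied constants and exponents $C$ may depend on $f$. Put $Q=8q$. Let $\kappa=0$ if $\omega=1$, and $\kappa=1$ otherwise. The normalized Hecke eigenvalues $\lambda(n)$ are real. For an integer $m\ne0$ put
$$L(z,m)=z^\kappa\sum_{(n,Q)=1}\frac{\lambda(n)}{n^{1/2+z}}\Big(\frac mn\Big)=z^\kappa\prod_{p\nmid Q}L_p(z),\qquad L_p(z)^{-1}=1-\frac{\lambda(p)(\frac mp)}{p^{1/2+z}}+\frac{\omega(p)(\frac mp)^2}{p^{1+2z}}.$$

We use the following standard facts (see [KS], [GJ] and [IK, Ch. 5]).

**(F1)** The local parameters of $f$ and its twists satisfy the Ramanujan bound with exponent $7/64$.

**(F2)** For squarefree $k$, the function $L(z,k)$ is entire, has polynomial growth in vertical strips, and satisfies $L(i\tau,k)\ll|k|(2+|\tau|)^2$. For $K/2<|k|\le K$ the functional equation reads
$$L(z,k)=K^{-2z}\rho_k(z)L(-z,k),$$
where $\rho_k$ is holomorphic and $\ll 2+|z|$ in $|\Re z|\le\frac14$.

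**(F3)** With the Euler factors at $Q$ removed, the functions
$$\mathsf S(z)=z^\kappa L^Q(1+2z,\mathrm{sym}^2f),\qquad \mathsf R(z)=zL^Q(1+z,f\times f)$$
are entire, of polynomial growth in vertical strips, and non-zero for $\Re z\ge0$. Their reciprocals, and each derivative of these, have polynomial growth in $0\le\Re z\le10$. Moreover
$$\sum_{p\le y}\frac{\lambda(p)^2}p=\log\log y+\text{const}+O\big((\log y)^{-2}\big).$$
The same holds for $\sum_{p\le y}\omega(p)/p$, with leading term $(1-\kappa)\log\log y$.

### The random model

Let $\mathbf X(p)\in\{0,\pm1\}$ be independent symmetric variables that vanish with probability $1/(p+1)$. Extend $\mathbf X$ completely multiplicatively. We write $\mathbb E$ for the expectation after replacing $(\frac m\cdot)$ by $\mathbf X$. We write $\mathbb E_c$ for the variant in which $\mathbf X(p)$ vanishes with probability $1/p$ if $p\nmid c$, and always vanishes if $p\mid c$.

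For bounded $\beta$ and $\Re z_i\ge-\frac1{10}$, Taylor expansion and (F1) give
$$\mathbb E\Big[L_p(z_1)L_p(z_2)e^{\beta\lambda(p)\mathbf X(p)/\sqrt p}\Big]=1+\frac{\lambda(p)^2(\beta+p^{-z_1}+p^{-z_2})^2+(\lambda(p)^2-2\omega(p))(p^{-2z_1}+p^{-2z_2})}{2p}+O(p^{-9/8}).\tag{1}$$
A factor $L_p(z_i)$ may be deleted by setting $p^{-z_i}=0$. Hence, by analytic continuation,
$$\mathbb E[L(z_1)L(z_2)]=\frac{\mathsf S(z_1)\mathsf S(z_2)\mathsf R(z_1+z_2)}{z_1+z_2}\,G(z_1,z_2),\qquad \mathbb E[\mathbf X(l)L(z)]=\mathsf S(z)G_l(z),\tag{2}$$
where $G\ll1$ and $G_l\ll l$ are holomorphic for real parts $\ge-\frac1{10}$. The same holds for $\mathbb E_c$, with an extra factor $c^{1/10}$ in the bounds.

### Smooth blocks

For real $x,t$ put
$$a(m;x,t)=\frac1{2\pi i}\int_{(1)}L(z,m)\,e^{xz+(z-it)^2}\,dz .$$
This is a smooth sum over $n\approx e^x$, and its complex conjugate is $a(m;x,-t)$. Uniformly in $x$,
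$$\mathbb E_c|a(\cdot\,;x,t)|^2\ll c^{1/10}(2+|t|)^C.\tag{3}$$
For $x\le0$ this is immediate. For $x>0$, use (2) and move to $\Re z_1=-\frac1{10}$, $\Re z_2=\frac1{20}$. The residue at $z_1=-z_2$ does not depend on $x$.

Since $L(z,v^2m)=L(z,m)\prod_{p\mid v,\,p\nmid Q}L_p(z)^{-1}$, we have
$$|a(v^2m;x,t)|\le\sum_{n\mid v^2}c_n|a(m;x-\log n,t)|,\qquad \sum_{n\mid v^2} c_n\ll v^{1/10},\tag{4}$$
with $c_n$ independent of $m$.

For smooth, rapidly decaying $g$, Fourier inversion gives
$$\int L(i\tau,m)e^{ix\tau}g(\tau)\,d\tau=\sqrt{\tfrac2\pi}\iint a(m;x+y,t')\Big(\int g(\tau)e^{-(\tau-t')^2-iy\tau}d\tau\Big)dy\,dt'.\tag{5}$$
If $g,g',g''\ll e^{-|\tau-t|}$, integration by parts shows that (5) is $\ll a^*(m;x,t)$, where
$$a^*(m;x,t)=\iint|a(m;x+y,t')|\,\frac{e^{-|t'-t|}}{1+y^2}\,dy\,dt'.\tag{6}$$
This bound is pointwise, so $g$ may depend on $m$. In two variables the same argument gives a product of two factors $a^*$.

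## 3. Poisson summation

Let $A\ge4$ and $K_0\ge1$ be parameters, and let $\sum^\flat$ denote a sum over squarefree integers. Put
$$\mathfrak n(K,x,t)=\frac1{K(1+K/K_0)^2}\sum_{K/2<|k|\le K}^{\flat}|a(k;x,t)|^2,\qquad B=\sup_{K\ge1,\,x,\,t}\frac{\mathfrak n(K,x,t)}{(2+|t|)^A}.$$
By (F2), $B$ is finite.

A *kernel at heights $t_1,t_2$* is a smooth function $H(y;z_1,z_2)$ with the following properties. It is supported in $\frac14\le|y|\le8$, it is holomorphic in $-\frac14\le\Re z_i\le5$, and
$$\partial_y^jH\ll_j\exp\Big(-2\sum_i|\Im z_i-t_i|\Big).$$

**Lemma 3.** *Let $\xi$ be a bounded function modulo $Q$, invariant under multiplication by squares of units, with mean $\bar\xi$. Let $l,c,Q$ be pairwise coprime, let $Z>0$, and put $T=2+|t_1|+|t_2|$. For a kernel $H$ put*
$$b(m,y)=\int_{(1)}\int_{(1)}L(z_1,m)L(z_2,m)\,e^{x_1z_1+x_2z_2}H(y;z_1,z_2)\,dz_1\,dz_2 .$$
*Then, with $K^*=le^{x_1+x_2}/Z$,*
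$$\sum_m\xi(m)\Big(\frac ml\Big)b\Big(c^2m,\frac mZ\Big)=Z\bar\xi\int\mathbb E_c[\mathbf X(l)b(\cdot,y)]\,dy+O_A\Big(l^2c^{1/2}e^{(x_1+x_2)/2}BT^{A+C}\Big(1+\frac{K^*}{K_0}\Big)^2\Big).$$
*The exponent $C$ is independent of $A$, and the implied constant is independent of $K_0$. The one-variable analogue holds with $x_2=0$ and with $1+B$ in place of $B$.*

*Proof.* Let $G_k(n)$ be the Gauss sum of [So, Lemma 2.3]. It equals $\sum_{a\bmod n}(\frac an)e(ak/n)$ times a unit depending on $n\bmod4$. It is multiplicative in odd $n$, and satisfies
$$G_k(p)=\Big(\frac kp\Big)\sqrt p,\qquad G_k(p^2)=-p\ \text{ if }p\,\|\,k,\qquad G_k(p^\beta)=0\ \text{ if }\beta\ge v_p(k)+2.$$
Also $G_0(n)=n\,\mathbb E_1\mathbf X(n)$. For $(n,Q)=1$, Poisson summation modulo $Qn$ gives
$$\sum_m\xi(m)\Big(\frac mn\Big)W\Big(\frac mZ\Big)=\frac Zn\Big(\bar\xi\, G_0(n)\widehat W(0)+\sum_{k\ne0}\sum_{\delta\mid Q}c_{k,\delta}\,G_{\delta k}(n)\widehat W\Big(\frac{kZ}{Qn}\Big)\Big).$$
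Here $\delta$ takes both signs, and $c_{k,\delta}\ll1$ is independent of $n$. Indeed, the factor multiplying $G_k(n)$ depends only on the class of $n$ in $(\mathbb Z/Q)^\times$ modulo squares. It is therefore a combination of the characters $(\frac\delta n)$, and $(\frac\delta n)G_k(n)=G_{\delta k}(n)$.

Expand $b$ on the lines $\Re z_i=5$ and apply this formula with $n=ln_1n_2$. The term $k=0$ gives the main term.

For $k\neq0$, write $\delta k=k_1k_2^2$ with $k_1$ squarefree. By Mellin inversion,
$$\widehat H(\pm y;z)=\int_{(\sigma)}H_\pm(s;z)\,y^{-s}ds\qquad(y>0,\ \sigma>0),$$
where $H_\pm$ decays faster than any power of $|s|$. Put $u_i=z_i-s+\frac12$. The sum over $n_1,n_2$ becomes $l^{s-1/2}$ times
$$\sum_{(n_1n_2,Qc)=1}\frac{\lambda(n_1)\lambda(n_2)}{n_1^{1/2+u_1}n_2^{1/2+u_2}}\frac{G_{\delta k}(ln_1n_2)}{\sqrt{ln_1n_2}}=L(u_1,k_1)L(u_2,k_1)\,\frac{(u_1+u_2)\,Y(u_1,u_2)}{\mathsf S(u_1)\mathsf S(u_2)\mathsf R(u_1+u_2)}.\tag{7}$$

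We claim that $Y$ is holomorphic and $\ll l(ck_2)^{1/2}$ for $\Re u_i\ge-\frac1{100}$. There are three kinds of primes $p\nmid Q$.

* If $p\nmid lck_2$, then, whether or not $p\mid k_1$, the local factor on the left of (7) divided by $L_p(u_1)L_p(u_2)$ is
$$1-\frac{\lambda(p^2)}{p^{1+2u_1}}-\frac{\lambda(p^2)}{p^{1+2u_2}}-\frac{\lambda(p)^2}{p^{1+u_1+u_2}}+O(p^{-9/8}).$$
So $Y_p=1+O(p^{-9/8})$.
* If $p\mid c$, then $Y_p\ll1$.
* If $p^v\,\|\,l$ and $p^w\,\|\,k_2$ with $v+w\ge1$, only terms with $v_p(n_1n_2)\le2w+2-v$ occur. The bound $|G_k(n)|\le n$ gives $Y_p\ll p^{v/2+0.12(2w+2-v)}\le p^{0.62v+0.48w}$.

This proves the claim.

Take $\sigma=\frac34$ if $|k_1|k_2^2\le K^*$, and $\sigma=4$ otherwise. Move the $z_i$ so that $\Re u_i=0$. By (F3), no poles are crossed. By (F3) and (6), the pair $(k,\delta)$ contributes
$$\ll\frac{Z\,l(ck_2)^{1/2}T^C}{(le^{x_1+x_2})^{1/2}}\Big(\frac{K^*}{|k_1|k_2^2}\Big)^{\sigma}\int\frac{a^*(k_1;x_1,t_1-\tau)\,a^*(k_1;x_2,t_2-\tau)}{(1+|\tau|)^{A+2}}\,d\tau .$$
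By Cauchy–Schwarz and Minkowski, the integral summed over $K/2<|k_1|\le K$ is $\ll BT^AK(1+K/K_0)^2$. With the weight $(K^*/|k_1|k_2^2)^\sigma$, the sum over all $k_1$ is
$$\ll BT^AK^*k_2^{-2}(1+K^*/K_0)^2.$$
The sum over $k_2$ converges, and the lemma follows. For one variable, set $n_2=1$ and delete the factors involving $u_2$. ∎

## 4. A mean value bound without logarithms

**Proposition 4.** *There is an $A$ such that, for all $K\ge1$ and all real $x,t$,*
$$\sum_{0<|k|\le K}^\flat|a(k;x,t)|^2\ll K(2+|t|)^A.$$

*Proof.* We show that $B\ll1$ uniformly in $K_0$. The result then follows on letting $K_0\to\infty$. Write $T=2+|t|$.

*Inflation.* Let $P\ge e^x/K$ be large, and let $p\in(P,2P]$ be prime. By (F1),
$$|a(k;x,t)|\le|a(kp^2;x,t)|+O(P^{-1/4})\sum_{j=1,2}|a(k;x-j\log p,t)|.$$
Square this, sum over $k$, and average over $p$. The integers $kp^2$ are distinct, so by positivity we may extend their sum to a smooth sum over all $|m|\asymp KP^2$. Apply Lemma 3 with $\xi=l=c=1$ and $Z=KP^2$, noting that $K^*\le K$, and use (3). There are $\gg P/\log P$ primes $p$, so
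$$\mathfrak n(K,x,t)\ll P^2T^C+BT^{A+C}P^{-1/2}(1+e^x/K).$$
For small $\delta>0$, choose $P=(T^{C+2}(1+e^x/K)/\delta)^2$. This gives
$$\mathfrak n(K,x,t)\ll\delta^{-4}T^{5C+8}(1+e^x/K)^4+\delta BT^{A-2}.\tag{8}$$

*Reflection.* Suppose $x>\log K$. Apply (F2), then (5), and shift the inner integral of (5) by $\pm i/4$. We obtain
$$|a(k;x,t)|\ll T\iint|a(k;2\log K-x+y,t')|\,e^{-|y|/4-|t'+t|}\,dy\,dt'.$$
Apply Minkowski's inequality. Use (8) where $e^y\le(T/\delta)^4$, and the definition of $B$ elsewhere. This gives
$$\mathfrak n(K,x,t)\ll\delta^{-20}T^{5C+26}+\delta BT^A.$$

By (8), the same bound holds for $x\le\log K$. Take $A=5C+26$. Then $B\ll\delta^{-20}+\delta B$, with a constant independent of $\delta$ and $K_0$. Since $B$ is finite, a sufficiently small $\delta$ gives $B\ll1$. ∎

## 5. Twisted moments

The family $\mathcal D$ consists of the squarefree integers of one sign in one coset of the squares in $(\mathbb Z/Q)^\times$. Let $\xi$ be the indicator function of that coset. Fix a non-zero smooth $W\ge0$, supported on those $y$ of the appropriate sign with $\frac12<|y|<1$. Put $\mathcal L=\log X$ and
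$$\mathrm E[F]=\frac1{c_0X}\sum_{d\in\mathcal D}W\Big(\frac dX\Big)F(d),\qquad c_0=\bar\xi\prod_{p\nmid Q}(1-p^{-2})\int W.$$
We write $\mathrm P$ and $\|\cdot\|$ for the corresponding measure and $L^2$ norm. We abbreviate $a(x)=a(d;x,0)$, which is real.

**Proposition 5.** *For $(l,Q)=1$ and $x,x_1,x_2\le\mathcal L$,*
$$\mathrm E[\chi_d(l)]=\mathbb E[\mathbf X(l)]+O(lX^{-1/2}),\tag{9}$$
$$\mathrm E[\chi_d(l)a(x_1)a(x_2)]=\mathbb E[\mathbf X(l)a(x_1)a(x_2)]+O\big(l^2e^{(x_1+x_2-2\mathcal L)/8}\big).\tag{10}$$
*If $H$ is a one-variable kernel at height $0$, and $\bar H(z)$ is its $W$-weighted mean over $y$, then*
$$\mathrm E\Big[\chi_d(l)\int_{(1)}L(z,d)e^{xz}H\big(\tfrac dX;z\big)dz\Big]=\int_{(1)}\mathbb E[\mathbf X(l)L(z)]e^{xz}\bar H(z)\,dz+O\big(l^2e^{(x-2\mathcal L)/8}\big).\tag{11}$$

*Proof.* Insert $\mu^2(d)=\sum_{c^2\mid d}\mu(c)$. Only $c$ coprime to $Ql$ contribute. For (9), use periodicity modulo $Ql$ for each $c\le\sqrt X$.

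For (10), let $Y\ge1$. In the terms with $c>Y$, write $d=v^2k$ with $k$ squarefree, so that $c\mid v$. By (4) and Proposition 4, these terms contribute
$$\ll\sum_{v>Y}\tau(v)v^{1/5-2}\ll Y^{-1/2}.$$
To the terms with $c\le Y$, apply Lemma 3 with $Z=X/c^2$ and $K_0\to\infty$. The errors total $O(l^2Y^{3/2}e^{(x_1+x_2)/2}/X)$.

By (3) and Cauchy–Schwarz, extending the main terms to all $c$ costs $O(Y^{-1/2})$. The complete sum over $c$ gives the stated expectation, because
$$\sum_{(c,Q)=1}\frac{\mu(c)}{c^2}\,\mathbb E_c\mathbf X(n)=\mathbb E\mathbf X(n)\prod_{p\nmid Q}(1-p^{-2}).$$
Now take $Y=e^{(2\mathcal L-x_1-x_2)/4}$.

The proof of (11) is the same. Use (6) for the terms $c>Y$, and use (2) on $\Re z=0$ to extend the main terms. ∎

## 6. A mollifier for each scale

### The decomposition

For $d\in\mathcal D$, the completed $L$-function times $z^\kappa$ is proportional to
$$\Lambda_d(z)=|d|^z\gamma(z)L(z,d)=(-1)^\kappa\varepsilon\,\Lambda_d(-z).$$
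Here $\gamma$ contains the gamma factors and the Euler factors at $Q$. It is independent of $d$, holomorphic and polynomially bounded in $-\frac14\le\Re z\le5$, and normalized by $\gamma(0)=1$.

For $r\in\{0,1,2\}$ with $(-1)^r=(-1)^\kappa\varepsilon$, put
$$V_r(d)=\frac{r!}{2\pi i}\int_{(1)}\Lambda_d(z)e^{z^2}\frac{dz}{z^{r+1}}=\frac{r!}2\operatorname*{Res}_{z=0}\frac{\Lambda_d(z)e^{z^2}}{z^{r+1}}.$$
If $V_r(d)\ne0$, then $L(s,f\otimes\chi_d)$ vanishes to order at most $r-\kappa$ at $\frac12$. So Theorem 1 follows once we show $\mathrm P(V_r\ne0)\gg1$ for $r=1,2$.

Expanding $(|d|/X)^z\gamma(z)$ to order $r$ at $z=0$ gives
$$V_r=\sum_{k\le r}b_k(d)\int_0^\infty a(\mathcal L-y)\,y^k\,dy+\mathcal R,\qquad b_r=1,\quad b_k\ll1.$$
The remainder $\mathcal R$ is an integral as in (11) with $x=\mathcal L$. By (6) and Proposition 4, $\|\mathcal R\|\ll1$.

Let $I=\lfloor\log\mathcal L\rfloor$, and let $J\le I/2$ be a sufficiently large integer. **Implied constants below do not depend on $J$.** Put
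$$h_j=\mathcal Le^{-j},\qquad D_j=j^3h_j.$$
Fix a smooth function $\psi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Consider the partition of unity
$$\psi_*(y)=\psi\Big(\frac y{D_J}\Big),\qquad\psi_j(y)=\psi\Big(\frac y{D_{j+1}}\Big)-\psi\Big(\frac y{D_j}\Big)\ \ (J\le j<I),\qquad\psi_I(y)=1-\psi\Big(\frac y{D_I}\Big).$$
For each index $j\in\{*,J,\dots,I\}$ put
$$F_{j,k}=\int_0^\infty a(\mathcal L-y)\,y^k\psi_j(y)\,dy.$$
Then
$$|V_r-F_{*,r}|\le N_*+\sum_{j=J}^IN_j,\tag{12}$$
where, for a suitable constant $C_1$,
$$N_*=C_1\sum_{k<r}|F_{*,k}|,\qquad N_j=C_1\sum_{k\le r}|F_{j,k}|+1_{j=I}\,|\mathcal R|.$$

### The mollifiers

For $J\le i<I$ put
$$P_i=\sum_{\substack{h_{i+1}<\log p\le h_i\\ p\nmid Q}}\frac{\lambda(p)\chi_d(p)}{\sqrt p},\qquad \mathcal E_i(u)=\sum_{k\le100i^2}\frac{u^k}{k!}.$$
The polynomial $\mathcal E_i$ is an even-degree truncation of $e^u$, so it is positive on $\mathbb R$. For a real sequence $\alpha$ with $|\alpha_i|\le2$, put
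$$M_j(\alpha)=\prod_{j\le i<I}\mathcal E_i(\alpha_iP_i)>0.$$

Let $\mathcal G$ be the set of $d$ with $|P_i|\le i^2$ for all $J\le i<I$. On $\mathcal G$ we have $\mathcal E_i(\alpha_iP_i)=e^{\alpha_iP_i}(1+O(e^{-i}))$. Hence
$$M_j(\alpha)\asymp\exp\Big(\sum_{i\ge j}\alpha_iP_i\Big)\quad\text{on }\mathcal G.\tag{13}$$
Here and below, sums over $i$ are restricted to $J\le i<I$.

**Lemma 6.** *For $0\le k\le2$ and $J\le j\le I$:*

1. $\|M_J(\alpha)\|\ll\exp(\sum\alpha_i^2)$, $\ \mathrm E[M_J(\alpha)^4]\ll\mathcal L^C$, *and* $\mathrm P(\mathcal G^c)\ll e^{-J^2}$.
2. $\|N_jM_j(\alpha)\|\ll j^Ch_j^{r-1/2}\exp\big(\sum_{i\ge j}(1+\alpha_i)^2\big)$.
3. $\|F_{*,k}M_J(\alpha)\|\ll e^{2J}\mathcal L^{k-1/2}\exp\big(\sum(1+\alpha_i)^2\big)$.
4. $\mathrm E[F_{*,r}M_J(\alpha)]\asymp\mathcal L^rh_J^{-1/2}\exp\big(\frac12\sum(1+\alpha_i)^2\big)$. *If $r=0$, this also holds with $V_0$ in place of $F_{*,0}$.*

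*Proof.* **Passing to the model.** Define the *size* of $\sum c_l\chi_d(l)$ to be $\sum|c_l|l^2$. Size is submultiplicative, and $P_i$ has size at most $e^{4h_i}$. Hence $M_j(\alpha)$ has size
$$\exp\Big(O\Big(\sum_{i\ge j}i^2h_i\Big)\Big)=\exp(O(D_j/j)).$$
The weights $\psi_j$ with $j<I$ are supported in $y\ge D_j/e$, and $\psi_*$ is supported in $y\ge D_J$. Since $J$ is large, Proposition 5 lets us replace $\mathrm E$ by $\mathbb E$ with the following errors:

* $O(e^{-D_j/20})$ for $F_{j,k}^2M_j^2$ with $j<I$;
* $O(e^{-D_J/20})$ for $F_{*,k}^2M_J^2$;
* $O(X^{-1/20})$ for the moments in parts 1 and 4, and for $P_i^{2i^2}$.

All of these are acceptable. For $j=I$ we have $M_I=1$ and $h_I\asymp1$, and part 2 follows directly from Proposition 4 and Minkowski's inequality.

**One block of primes.** By (F3), over the primes of $P_i$,
$$\sum\frac{\lambda(p)^2}p=1+O(h_i^{-1}),\qquad\sum\frac{\lambda(p)^2-2\omega(p)}p=2\kappa-1+O(h_i^{-1}).$$
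In the model, $P_i$ is therefore sub-Gaussian with bounded variance. Thus $\mathbb EP_i^{2m}\le(Cm)^m$. It follows that $\mathcal E_i(\alpha_iP_i)-e^{\alpha_iP_i}$ is $O(e^{-i})$ in every fixed $L^p$ norm.

Let $L^{(i)}(z)$ be the product of $L_p(z)$ over the same primes. Its fixed moments are bounded for $\Re z\ge-1/(10h_i)$. Put $\epsilon_i=e^{-i}+h_i^{-1}$, so that $\sum\epsilon_i\ll1$. For such $z,z_1,z_2$, with $\zeta_0=|z_1|+|z_2|$, formula (1) gives
$$\big|\mathbb E[L^{(i)}(z_1)L^{(i)}(z_2)\mathcal E_i(\alpha_iP_i)^2]\big|\le\exp\Big(2(1+\alpha_i)^2+2\kappa-1+O\big(\epsilon_i+\min(1,\zeta_0h_i)\big)\Big),\tag{14}$$
$$\big|\mathbb E[L^{(i)}(z)\mathcal E_i(\alpha_iP_i)]\big|\le\exp\Big(\tfrac12(1+\alpha_i)^2+\kappa-\tfrac12+O(\epsilon_i+|z|h_i)\Big).\tag{15}$$
At $z=0$ all factors are positive, and (15) holds with equality. Similarly, $\mathbb E[\mathcal E_i(\alpha_iP_i)^2]=\exp(2\alpha_i^2+O(\epsilon_i))$ and $\mathbb E[\mathcal E_i(\alpha_iP_i)^4]\ll1$.

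**Part 1** follows from these last estimates by independence, and from Markov's inequality applied to $P_i^{2i^2}$.

**Parts 2 and 3.** Write $h=h_j$. For $\Re z>0$, partial summation in (F3) gives
$$\sum_{\log p>h}\frac{\lambda(p)^2}{p^{1+z}}=\int_h^\infty e^{-zv}\frac{dv}v+O(1+|z|).$$
The same holds for $\lambda(p)^2-\omega(p)$, with the integral multiplied by $\kappa$. The exponential of the integral is $\ll1+1/(h|z|)$. So, by (1), the primes with $\log p>h$ contribute
$$\ll e^{C\zeta_0}\Big(1+\frac1{h|z_1+z_2|}\Big)\prod_{\nu=1,2}\Big(1+\frac1{h|z_\nu|}\Big)^\kappa$$
to $\mathbb E[L(z_1)L(z_2)M_j^2]$. Multiply by $|z_1z_2|^\kappa$ and by the bounds (14), using $e^{I-j}\asymp h$. The primes with $\log p\le h_I$ contribute $O(1)$. For $\Re z_1,\Re z_2>0$ we obtain
$$\mathbb E[L(z_1)L(z_2)M_j^2]\ll\frac{e^{C\zeta_0}(1+h\zeta_0)^C}{h}\Big(1+\frac1{h|z_1+z_2|}\Big)\exp\Big(2\sum_{i\ge j}(1+\alpha_i)^2\Big).\tag{16}$$

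Now
$$F_{j,k}=\frac1{2\pi i}\int L(z,d)X^ze^{z^2}\Psi_j(z)\,dz,\qquad \Psi_j(z)=\int_0^\infty y^k\psi_j(y)e^{-zy}dy.$$
We integrate on $\Re z=1/\mathcal L$, where $e^{z^2}$ absorbs the factor $e^{C\zeta_0}$.

For $J\le j<I$ we have $\Psi_j(z)\ll_n D_j^{k+1}(1+D_j|z|)^{-n}$ for every $n$. So (16) gives
$$\mathbb E[F_{j,k}^2M_j^2]\ll\frac{D_j^{2k}}{h_j}\Big(1+\frac{D_j}{h_j}\log\Big(2+\frac{\mathcal L}{D_j}\Big)\Big)\exp\Big(2\sum_{i\ge j}(1+\alpha_i)^2\Big).$$
Since $h_j\ge1$ and $k\le r$ in $N_j$, this proves part 2.

Integration by parts gives $\Psi_*(z)=z^{-k-1}\phi(D_Jz)$, where
$$\phi(w)=\int_1^2\big(y^k\psi(y)\big)^{(k+1)}e^{-wy}dy.$$
The function $\phi$ is entire, decays rapidly in vertical strips, and has $\phi(0)=k!$. Hence
$$\int|\Psi_*(z)|(1+h_J|z|)^C\,|dz|\ll J\mathcal L^k.$$
Also $1/(h_J|z_1+z_2|)\le e^J$. Part 3 now follows from (16).

**Part 4.** Put $\mathfrak e(z)=\mathbb E[L(z)M_J(\alpha)]$. By (2), this is holomorphic and $\ll e^{O(D_J/J)}(1+|z|)^C$ in $-\frac1{10}\le\Re z\le1$. Moving to $\Re z=-\frac1{10}$ gives
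$$\mathrm E[F_{*,r}M_J]=\operatorname*{Res}_{z=0}\frac{\mathfrak e(z)X^ze^{z^2}\phi(D_Jz)}{z^{r+1}}+O(X^{-1/20}),\qquad \mathrm E[V_0M_J]=\mathfrak e(0)+O(X^{-1/20}).$$

Let $|z|\le1/(10h_J)$. The factor $z^\kappa$ and the primes with $\log p>h_J$ together contribute
$$\mathsf S(z)\exp\Big(-\sum_{\log p\le h_J}\frac{\lambda(p^2)}{p^{1+2z}}+O(1)\Big)$$
to $\mathfrak e(z)$. This has absolute value $\asymp h_J^{-\kappa}$, and is positive at $z=0$. Combining it with (15) gives
$$\mathfrak e(z)\ll\mathfrak e(0)\asymp h_J^{-1/2}\exp\Big(\tfrac12\sum(1+\alpha_i)^2\Big).$$
By Cauchy's estimates on $|z|=1/(10D_J)$, the residue equals $\mathcal L^r\mathfrak e(0)(1+O(D_J/\mathcal L))$. Since $D_J/\mathcal L=J^3e^{-J}$ is small, part 4 follows. ∎

## 7. Proof of Theorem 1

Let $r\in\{1,2\}$. Let $J$ be a large constant, put $\ell=300J$ and $J_1=J+\ell$, and let $X\to\infty$. Take
$$w=M_J(\alpha),\qquad\alpha_i=\begin{cases}-\frac12,&i<J_1,\\-1,&i\ge J_1.\end{cases}$$
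We mollify only halfway on the first $\ell$ blocks so that the exceptional set $\mathcal B$ below is small enough.

Write $F=F_{*,r}$ and $\mathfrak m=\mathrm E[Fw]$. Lemma 6 gives
$$\mathfrak m\gg\mathcal L^{r-1/2}e^{\ell/8},\qquad\|Fw\|\ll e^{2J+\ell/8}\,\mathfrak m,\qquad\|N_*w\|=o(\mathfrak m).\tag{17}$$
Because $r\ge1$, we also have $h_j^{r-1/2}\le\mathcal L^{r-1/2}e^{-j/2}$.

**The pieces with $j<J_1$.** Let $\beta_i=-\frac34$ for $j\le i<J_1$, and $\beta_i=-1$ for $i\ge J_1$. By (13), on $\mathcal G$,
$$w\asymp M_j(\beta)\exp\Big(-\tfrac12\sum_{i<j}P_i+\tfrac14\sum_{j\le i<J_1}P_i\Big).$$
Cauchy–Schwarz, (13) and parts 1 and 2 of Lemma 6 give
$$\mathrm E[N_jw1_{\mathcal G}]\ll j^Ch_j^{r-1/2}e^{(J_1-j)/16}\cdot e^{(j-J)/4+(J_1-j)/16}\ll j^Ce^{-3j/8}\,\mathfrak m.$$
Hence, if $J$ is large enough,
$$\sum_{J\le j<J_1}\mathrm E[N_jw1_{\mathcal G}]\le\frac{\mathfrak m}8.\tag{18}$$

**The pieces with $j\ge J_1$.** Here we use the moment of order $\frac12$. By Hölder's inequality and (13),
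$$\mathrm E[(N_jw)^{1/2}1_{\mathcal G}]\ll\|N_jM_j(\alpha)\|^{1/2}\,\Big\|1_{\mathcal G}\exp\Big(\tfrac13\sum_{i<j}\alpha_iP_i\Big)\Big\|^{3/2}.$$
By Lemma 6, the right side is
$$\ll j^C\big(h_j^{r-1/2}\big)^{1/2}\exp\Big(\frac{\ell}{24}+\frac{j-J_1}6\Big).$$
Divide by $\mathfrak m^{1/2}$ and use $j\ge\ell+(j-J_1)$. This gives
$$\mathrm E\big[(N_jw/\mathfrak m)^{1/2}1_{\mathcal G}\big]\ll j^C\exp\Big(-\frac\ell4-\frac\ell{48}-\frac{j-J_1}{12}\Big).$$

Let $\mathcal B$ be the set of $d\in\mathcal G$ with $\sum_{j\ge J_1}N_jw>\mathfrak m/8$. The square root is subadditive, so Markov's inequality gives
$$\mathrm P(\mathcal B)\ll\ell^Ce^{-\ell/4-\ell/48}.$$
By (17), Cauchy–Schwarz and $\ell=300J$,
$$\mathrm E\big[|F|w1_{\mathcal B\cup\mathcal G^c}\big]\ll\Big(\ell^Ce^{2J-\ell/96}+e^{2J+\ell/8-J^2/2}\Big)\mathfrak m\ll e^{-J}\mathfrak m.\tag{19}$$
Fix $J$ so large that (18) holds and the left side of (19) is at most $\mathfrak m/8$.

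**Conclusion.** If $V_r(d)=0$, then $|F|\le N_*+\sum_j N_j$ by (12). Combining (17), (18), (19) and the definition of $\mathcal B$, we get
$$\mathrm E\big[|F|w1_{V_r=0}\big]\le\big(\tfrac38+o(1)\big)\mathfrak m.$$
Therefore, for large $X$,
$$\frac{\mathfrak m}2\le\mathrm E\big[|F|w1_{V_r\ne0}\big]\le\|Fw\|\,\mathrm P(V_r\neq0)^{1/2}.$$
By (17), $\mathrm P(V_r\ne0)\gg e^{-4J-\ell/4}$. This is a positive constant, which proves Theorem 1. ∎

## 8. Proof of Theorem 2

Here $\kappa=r=0$, and $V_0$ is a positive multiple of $L(\frac12,f\otimes\chi_d)$. Guo [G] proved that the central $L$-value of a cusp form on $\mathrm{GL}(2)$ with trivial central character is non-negative. So $V_0\ge0$.

Take $J=\lceil I^{2/3}\rceil$. Then $e^J=\mathcal L^{o(1)}$, and $\mathrm P(\mathcal G^c)$ is smaller than any fixed negative power of $\mathcal L$. Put $\nu=2-\sqrt2$, and let $w=M_J(\alpha)$ with all $\alpha_i=\nu-1$. By Lemma 6,
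$$\mathfrak m:=\mathrm E[V_0w]=\mathcal L^{(\nu^2-1)/2+o(1)}.$$
By (12) and Lemma 6 with $\alpha=0$, we have $\|V_0\|\ll\mathcal L^C$. Hölder's inequality then gives $\mathrm E[V_0w1_{\mathcal G^c}]=o(\mathfrak m)$.

Fix a small $\delta>0$. Put $U_j=\sum_{i<j}(P_i-\nu)$, and let $\mathcal H$ be the set of $d\in\mathcal G$ with $|U_j|\le\delta I$ for all $J\le j\le I$.

Let $s=\pm\delta$. Apply part 4 of Lemma 6 with $\alpha_i$ increased by $s$ for $i<j$. By (13) and positivity,
$$\mathrm E\big[V_0w\,e^{sU_j}1_{\mathcal G}\big]\ll\mathfrak m\,e^{\delta^2I/2}.$$
Markov's inequality and a sum over $j$ give
$$\mathrm E[V_0w1_{\mathcal G\setminus\mathcal H}]\ll Ie^{-\delta^2I/2}\,\mathfrak m=o(\mathfrak m).$$
On $\mathcal H$ we have $w=\mathcal L^{\nu(\nu-1)+O(\delta)}$. Hence
$$\mathrm E[V_01_{\mathcal H}]\gg\mathcal L^{-(1-\nu)^2/2-O(\delta)}.\tag{20}$$

Now take all $\beta_i=\nu/2-1$. On $\mathcal H$,
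$$M_j(\beta)=e^{(I-j)(\nu^2/2-\nu)}\mathcal L^{O(\delta)}.$$
Part 2 of Lemma 6 therefore gives
$$\|N_j1_{\mathcal H}\|\ll\mathcal L^{O(\delta)}\exp\Big(-\tfrac14(I-j)(\nu^2-4\nu+2)\Big)=\mathcal L^{O(\delta)},$$
since $\nu^2-4\nu+2=0$. Part 3 gives the same bound for $F_{*,0}$. So $\|V_01_{\mathcal H}\|\ll\mathcal L^{O(\delta)}$ by (12).

Applying Cauchy–Schwarz to (20), we obtain
$$\mathrm P(V_0\ne0)\gg\mathcal L^{-(1-\nu)^2-O(\delta)}.$$
Since $(1-\nu)^2=3-2\sqrt2$ and $\delta$ is arbitrary, Theorem 2 follows. ∎
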